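\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf s}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title{Coupling of Brownian motions and\\ weak--strong uniqueness for the Ricci flow}
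\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define weak solutions of the Ricci flow by inequalities alone. The main one is a version of the coupling estimate for Perelman's $\LL$-distance. The time slices of a weak solution are merely metric spaces, classical solutions are weak solutions, and weak solutions satisfy a compactness theorem. We prove in every dimension that a weak solution starting from a closed Riemannian manifold is the classical solution for as long as the latter exists. The only ambiguity is a sudden passage to a covering space, which cannot occur if the manifold is simply connected or the solution is continuous in time.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$ and let $(g_t)_{t\in[0,T]}$ be a Ricci flow on $M$, so that
\begin{equation}\label{eq:RF}
\partial_t g_t=-2\Ric_{g_t}.
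\end{equation}
Brownian motion on this background runs backwards in time with generator $\Delta_{g_t}$. If it starts from $z=(p,t)$, we denote its law at time $s\le t$ by $\bar\nu_{z;s}$. In the backward time $\tau=T-t$, Perelman's $\LL$-distance $L(p,\tau_1;q,\tau_2)$ is the infimum of $\int_{\tau_1}^{\tau_2}\sqrt\tau\,(|\dot\gamma|^2+R)\,d\tau$ over curves from $p$ to $q$, where $R$ is the scalar curvature \cite{perelman}. Refining a theorem of Topping \cite{topping}, Kuwada and Philipowski proved:

\begin{theorem}[Theorem 2 in \cite{KP}]\label{thm:KP}
For $0\le\tau_1<\tau_2$, two Brownian motions $X$ and $Y$, parametrized by $\tau$, can be coupled so that
\[
r\mapsto 2(\sqrt{\tau_2r}-\sqrt{\tau_1r})\,L(X_{\tau_1r},\tau_1r;Y_{\tau_2r},\tau_2r)-2n(\sqrt{\tau_2r}-\sqrt{\tau_1r})^2
\]
is a supermartingale.
\end{theorem}

One motive for results of this kind is the wish to give \eqref{eq:RF} a meaning on singular spaces. A notion of weak solution should pass three tests. Classical solutions should be weak solutions. Limits of weak solutions should be weak solutions. And a weak solution with smooth initial data should be the classical one, for as long as that exists. The last two requirements pull in opposite directions. Coupling estimates survive limits because they are inequalities, but for the same reason one expects them to describe only supersolutions.

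We show that an estimate of the type of Theorem~\ref{thm:KP} passes all three tests. Its decisive feature is that the two particles run on different clocks. If the clocks are synchronized at the beginning and at the end, the estimate can be stated without mentioning $L$ or any curvature.

We use Bamler's framework \cite{bamler2}. A \emph{metric flow} over an interval consists of complete separable metric spaces $(\X_t,d_t)$ and probability measures $\nu_{x;s}$ on $\X_s$, for $x\in\X_t$ and $s\le t$, with $\nu_{x;t}=\delta_x$ and $\nu_{x;r}=\int\nu_{y;r}\,d\nu_{x;s}(y)$. They are subject to the following \emph{gradient property}, in which $\Phi$ is the distribution function of the normal law $N(0,2)$. If $s<t$, if $u:\X_s\to[0,1]$ is Borel, and if either $\sigma=0$ or $\Phi^{-1}\circ u$ is $\sigma^{-1/2}$-Lipschitz, then $x\mapsto\int u\,d\nu_{x;s}$ is either constant on $\X_t$ or equal to $\Phi\circ f$ with $\Lip f\le(t-s+\sigma)^{-1/2}$. The flow is \emph{$H$-concentrated} if
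\[
\iint d_s^2\,d\nu_{x;s}\,d\nu_{x';s}\le d_t^2(x,x')+H(t-s),\qquad x,x'\in\X_t .
\]
Every closed $n$-dimensional super Ricci flow, $\partial_tg\ge-2\Ric$, is an $H_n$-concentrated metric flow with $H_n=(n-1)\pi^2/2+4$ \cite{bamler2}.

Let $\bs=(s_0>\dots>s_m)$ be a partition and $(\G_j)$ a filtration. A \emph{Brownian chain} along $\bs$ is an adapted sequence $X_j\in\X_{s_j}$ such that, given $\G_j$, the law of $X_{j+1}$ is $\nu_{X_j;s_{j+1}}$.

\begin{definition}
An \emph{$\LL$-flow of dimension $n$} over $[0,T]$ or $[0,T)$ is an $H_n$-concentrated metric flow with nonempty slices and $\supp\nu_{x;s}=\X_s$ for $0<s<t$, such that the following hold for all $s<t$ and $x,x'\in\X_t$.
\begin{itemize}
\item[(G)] Every bounded Lipschitz function $f$ on $\X_s$ satisfies
\[
\log\int e^f\,d\nu_{x;s}\le\int f\,d\nu_{x;s}+(t-s)(\Lip f)^2 .
\]
\item[(C)] Let $\bs,\bs'$ be partitions of $[s,t]$ with the same number $m$ of steps, of lengths $a_j$ and $b_j$. Then there are Brownian chains $X$ along $\bs$ and $X'$ along $\bs'$, relative to a common filtration, with $X_0=x$, $X_0'=x'$ and
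\[
\E\,d_s^2(X_m,X_m')\le d_t^2(x,x')+\frac n2\sum_j(b_j-a_j)\log\frac{b_j}{a_j}.
\]
\end{itemize}
It is \emph{continuous} if the Wasserstein distance $W_1(\nu_{x;s},\nu_{x';s})$ is always continuous in $s\in[0,t)$.
\end{definition}

Condition (G) fixes the speed of the diffusion relative to the distance, and (C) is the coupling estimate. As initial condition we take Perelman's bound $\mathcal F\le n/2\tau$ for the conjugate heat kernel, in dual form and at time $0$ only.

\begin{definition}
A \emph{weak solution} with initial data $(M,g_0)$ is an $\LL$-flow of dimension $n=\dim M$ such that $\X_0=(M,d_{g_0})$ and
\begin{itemize}
\item[(I)] $\displaystyle\int_M\big(2\Delta_{g_0}f-|\nabla f|^2_{g_0}+R_{g_0}\big)\,d\nu_{x;0}\le\frac n{2t}$ \quad for all $f\in C^\infty(M)$, $t>0$ and $x\in\X_t$.
\end{itemize}
\end{definition}

For $t>0$ the slices carry no differentiable structure and no reference measure, and no maps between different slices are given. Our main result recovers all of this. Let $\varpi:\tilde M\to M$ be the universal covering.

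\begin{theorem}\label{thm:main}
Let $\X$ be a weak solution over $[0,T]$ with initial data $(M,g_0)$, and suppose that the classical solution $g_t$ exists on $[0,T]$. Then for $t<T$ there are $1$-Lipschitz maps
\[
(\tilde M,\varpi^*g_t)\xrightarrow{\ \psi_t\ }\X_t\xrightarrow{\ \phi_t\ }(M,g_t)
\]
which carry transition probabilities to transition probabilities, such that $\phi_0=\mathrm{id}$, $\phi_t\circ\psi_t=\varpi$ and $\psi_t$ has dense image. Moreover:
\begin{enumerate}
\item[(i)] If $M$ is simply connected or $\X$ is continuous, then $\phi_t$ is an isometry for every $t<T$. Thus $\X$ is the classical solution.
\item[(ii)] In general, for all but countably many $t<T$, the slice $\X_t$ is a smooth Riemannian manifold and $\phi_t$ is a Riemannian covering.
\end{enumerate}
\end{theorem}

\begin{remark}
Coverings do occur. Follow the classical solution up to a time $t_*$, use its lift to a finite connected cover for $t>t_*$, and project the transition probabilities to $M$ at times $s\le t_*$. By Theorem~\ref{thm:compact}(i) below, applied to the cover, this is a weak solution.
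\end{remark}

\begin{remark}
Condition (I) is used only to start the argument. The proof shows that an $\LL$-flow of dimension $n$ which is a closed $n$-dimensional Ricci flow on some time interval, however short, remains that Ricci flow up to coverings until the latter becomes singular.
\end{remark}

The other two tests are easier.

\begin{theorem}\label{thm:compact}
\begin{enumerate}
\item[(i)] Every Ricci flow on a closed connected manifold is a continuous weak solution.
\item[(ii)] Let $\X^i$ be $\LL$-flows of dimension $n$ over $[0,T]$, pointed at $x_i\in\X^i_T$. Then a subsequence converges, in Bamler's $\mathbb F$-sense, to an $\LL$-flow $\X$ of dimension $n$ over $[0,T)$. If the $\X^i$ are weak solutions with initial data $(M,g_0^i)$ and $g_0^i\to g_0$ in $C^2$, then $\X$ can be taken to be a weak solution with initial data $(M,g_0)$.
\end{enumerate}
\end{theorem}

In particular every $\mathbb F$-limit of closed Ricci flows, collapsed or not, is an $\LL$-flow. We do not prove that weak solutions exist beyond the first singular time, and we make no claim about their uniqueness or regularity there.

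\section{Remarks concerning related work}

McCann and Topping \cite{MT} characterized super Ricci flows by the contraction of the $L^2$-Wasserstein distance, which is the case $\bs=\bs'$ of (C). A pathwise version is in \cite{ACT}. Space-time costs were introduced by Topping \cite{topping} and Lott \cite{lott}, and the corresponding couplings were constructed in \cite{KP,cheng,AK}. On a static space, Wasserstein estimates at two different times encode an upper bound on the dimension \cite{kuwada,EKS}. Condition (G) is the Gaussian concentration of Hein and Naber \cite{HeN}.

The closest earlier work is that of Flaim and Hupp \cite{FH}. For smooth families of metrics they show that transport estimates of Topping--Lott type, and the associated dimensional Bochner inequalities, are equivalent to a curvature condition of M\"uller \cite{muller}. They interpret it as a lower curvature bound which Ricci flows share with static manifolds of nonnegative Ricci curvature. Theorem~\ref{thm:compact}(i) is a variant of these known estimates. What is new here is that such a one-sided condition determines the flow from its initial data, even among non-smooth competitors.

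Synthetic super Ricci flows were developed in \cite{sturm,KS,bamler2}. They have compactness properties but are far from unique. Synthetic Ricci flows have so far been defined by inequalities on path space \cite{HaN,CH}, or by adding an opposite, infinitesimal inequality along the flow \cite{sturm,ELS,FHS,lakzian}. Such definitions are known to single out Ricci flows among smooth families. But infinitesimal upper curvature bounds need not pass to limits without additional uniform hypotheses; see \cite{li}. In dimension three, the singular Ricci flows of Kleiner and Lott \cite{KL} are unique even through singularities \cite{BK}. They are by definition smooth spacetimes solving \eqref{eq:RF}. We know of no earlier synthetic notion for which both compactness and weak--strong uniqueness have been established.

Our comparison map is built by iterating barycentres, as in Picard's construction of manifold-valued martingales \cite{picard}. Lemma~\ref{lem:info} is a synthetic form of Bamler's bound on the Fisher information of the heat kernel \cite{bamler1}. Section~\ref{sec:compact} uses the nested distance of \cite{PP}.

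\section{Weak solutions in the absence of singularities}

\subsection{Proof of Theorem~\ref{thm:compact}(i)}

Write $\Box=\partial_t-\Delta$. If $\Box v=0$, then
\[
\Box|\nabla v|^2=-2|\Hess v|^2,\qquad \Box\Delta v=2\ip{\Ric,\Hess v},\qquad \Box R=2|\Ric|^2 .
\]
By the first identity, $v$ along Brownian motion is a martingale whose quadratic variation grows at rate at most $2(\Lip v_s)^2$, where $s$ is the initial time of $v$. This gives (G). The same argument applies on $\tilde M$. Continuity and full support are clear.

For a function $c$ of time put $Q=\frac14|\nabla v|^2+c\Delta v-c^2R$. Then
\begin{equation}\label{eq:bochner}
\Box Q=-\tfrac12|\Hess v-2c\Ric|^2+c'\tr(\Hess v-2c\Ric)\le\tfrac n2\,c'^2 .
\end{equation}
Take $v_0=-2f$ and $c(r)=1-r/t$. Since $Q\ge0$ at time $t$, we obtain (I).

For $z=(p,t)$ and $z'=(p',t')$ let $t_\sigma=t+\sigma(t'-t)$ and
\[
D(z,z')=\inf_\gamma\int_0^1\Big(|\dot\gamma_\sigma|^2_{g_{t_\sigma}}+(t'-t)^2R(\gamma_\sigma,t_\sigma)\Big)\,d\sigma ,
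\]
the infimum being over curves from $p$ to $p'$. For $t=t'$ this is the squared distance. Let $s=t-a$ and $s'=t'-b$ with $a,b>0$. We claim that $\bar\nu_{z;s}$ and $\bar\nu_{z';s'}$ have a coupling $\pi$ with
\begin{equation}\label{eq:onestep}
\int D\,d\pi\le D(z,z')+\frac n2(b-a)\log\frac ba .
\end{equation}
Optimal couplings can be chosen measurably \cite[Corollary 5.22]{villani}, so (C) follows by iteration.

Put $s_\sigma=s+\sigma(s'-s)$. By Kantorovich duality and the Hopf--Lax formula, it suffices to bound $\int f_1\,d\bar\nu_{z';s'}-\int f_0\,d\bar\nu_{z;s}$ by the right side of \eqref{eq:onestep} for every Lipschitz function $f$ on $[0,1]\times M$ with
\[
\partial_\sigma f+\tfrac14|\nabla f|_{g_{s_\sigma}}^2\le(s'-s)^2R_{g_{s_\sigma}}\quad\text{a.e.}
\]
This inequality is convex in $f$, so by mollification we may assume that $f$ is smooth. Let $v=v^\sigma$ solve the heat equation with value $f_\sigma$ at time $s_\sigma$. Let $c$ be affine with $c(s_\sigma)=s'-s$ and $c(t_\sigma)=t'-t$. Then
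\begin{align*}
\frac d{d\sigma}v^\sigma(\gamma_\sigma,t_\sigma)
&=\ip{\nabla v,\dot\gamma}+(t'-t)\Delta v+\int\big(\partial_\sigma f-(s'-s)\Delta f\big)\,d\bar\nu_{\gamma_\sigma,t_\sigma;s_\sigma}\\
&\le|\dot\gamma|^2+(t'-t)^2R+Q(\gamma_\sigma,t_\sigma)-\int Q\,d\bar\nu_{\gamma_\sigma,t_\sigma;s_\sigma}.
\end{align*}
By \eqref{eq:bochner} the last two terms add up to at most $\frac n2(b-a)^2/(a+\sigma(b-a))$. Integration in $\sigma$ gives \eqref{eq:onestep}. \qed

\subsection{Why uniqueness should hold}

The following two observations are only motivation and are not used later.

Consider a smooth family with $\partial_tg=-2S$. M\"uller's condition implies that $E=\Ric-S\ge0$ and $\Box\tr S\ge2|S|^2$. The first variation formula for $R$ then gives
\[
\frac d{dt}\int\tr E\,d\vol\le\int\big(2\ip{S,E}-\tr S\tr E\big)\,d\vol\le C\int\tr E\,d\vol .
\]
So if the defect $E$ in \eqref{eq:RF} vanishes initially, it vanishes forever.

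None of these quantities makes sense on a metric flow, and we use a probabilistic mechanism instead. Consider a martingale in $\R^n$ whose mean quadratic variation has density $2n\gamma(s)$ with $\gamma\le1$. Run a second copy on the clock $s-\eta c(s)$, where $c$ vanishes at both ends. By the triangle inequality in $L^2$, applied to each increment, any coupling ends with mean square distance at least $\frac n2\eta^2\int((c\gamma)')^2/\gamma$, to leading order in $\eta$. If $c'=-1$ wherever $\gamma<1$, this is at least $\frac n2\eta^2\int(c'^2+1-\gamma)$. But (C) allows only $\frac n2\eta^2\int c'^2$. Hence the martingale cannot lose any quadratic variation.

We will map the weak solution to $M$ so that its Brownian chains become approximate martingales. With equal clocks, (C) shows that the map is nearly $1$-Lipschitz, which plays the role of $\gamma\le1$. With different clocks it shows that almost no quadratic variation is lost. Because $g_t$ solves \eqref{eq:RF}, all errors are proportional to the loss itself, and on a short time interval they can be absorbed.

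\section{Comparison with the classical solution}\label{sec:comp}

In Sections~\ref{sec:comp}--\ref{sec:cover} we work under the hypotheses of Theorem~\ref{thm:main}. Unless indicated otherwise, constants $C$ depend only on the classical solution on $[0,T]$.

A \emph{morphism} over $[0,t_1]$ is a family of Borel maps $\phi:\X_t\to M_t:=M\times\{t\}$, $t\le t_1$, which is the identity for $t=0$ and satisfies $\phi_*\nu_{x;s}=\bar\nu_{\phi(x);s}$. The aim of this section is:

\begin{proposition}\label{prop:morphism}
There is a morphism over $[0,T]$.
\end{proposition}

\subsection{Preliminaries on metric flows}

The gradient property implies that $x\mapsto\int f\,d\nu_{x;s}$ has Lipschitz constant at most $\Lip f$ on each later slice. Equivalently, the transition probabilities do not increase $W_1$ \cite[Section 3]{bamler2}. For $x\in\X_t$, $y\in\X_s$ and $r>0$, concentration and (G) give
\begin{gather}
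\int W_1(\delta_{y'},\nu_{x;s})\,d\nu_{x;s}(y')\le\sqrt{H_n(t-s)},\label{eq:centre}\\
\nu_{x;s}\big\{d_s(y,\cdot)\ge W_1(\delta_y,\nu_{x;s})+r\big\}\le e^{-r^2/4(t-s)}.\label{eq:tail}
\end{gather}

\begin{lemma}\label{lem:sep}
Let $x,x'\in\X_t$. Suppose that for a sequence of times $s\uparrow t$ there are Borel functions $f_s$ on $\X_s$ and numbers $m_s,m_s'$ with $m_s'-m_s\to\ell$, such that $\nu_{x;s}\{f_s\ge m_s+r\}$ and $\nu_{x';s}\{f_s\le m_s'-r\}$ are at most $e^{-r^2/4(t-s)}$ for all $r>0$. Then $d_t(x,x')\ge\ell$. In particular, a morphism is $1$-Lipschitz on every slice.
\end{lemma}

\begin{proof}
We may assume $\ell>0$. Apply the gradient property with $\sigma=0$ to the indicator function of $\{2f_s\ge m_s+m_s'\}$. Since $\Phi^{-1}(e^{-r^2/4})\sim-r$ as $r\to\infty$, we get $d_t(x,x')\ge\ell-o(1)$. For the last assertion take $f_s=d_{g_s}(\phi(x),\phi(\cdot))$ and use (G) on $M$.
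\end{proof}

\subsection{Construction of the comparison map}

By Nash's theorem we may regard $(M\times[0,T],g_t+dt^2)$ as a submanifold of $\R^N$, with inclusion $\iota$. For $z\in M_t$ let $P_z$ be the orthogonal projection onto $T_zM_t$, and call a vector \emph{normal} at $z$ if $P_z$ annihilates it. Both $\partial_t\iota$ and $\Hess\iota$ are normal. Hence, for $\hat z\in M_{t-a}$, $\xi=P_z(\hat z-z)$ and a smooth function $f$,
\begin{equation}\label{eq:taylor}
f(\hat z)=f(z)+df(\xi)+\tfrac12\Hess f(\xi,\xi)-a\,\partial_tf+O\big(|\hat z-z|^3+a^{3/2}\big),
\end{equation}
with a constant depending on the $C^3$-norm of $f$.

Suppose that $\phi$ is a morphism over $[0,t_1]$, where $0\le t_1<T$. For a small number $h>0$, which will depend only on the classical solution, put
\[
t_0=\max(0,t_1-h),\qquad t_2=\min(T,t_1+h).
\]

\begin{lemma}\label{lem:extend}
The morphism $\phi$ extends to maps $\phi:\X_t\to M_t$, $t\le t_2$, which are $2$-Lipschitz as maps into $\R^N$ and satisfy, for $x\in\X_t$, $z=\phi(x)$ and $\nu=\nu_{x;t-a}$,
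\begin{equation}\label{eq:mart}
\Big|\int(\phi-z)\,d\nu\Big|\le Ca,\qquad\int|\phi-z|^4\,d\nu\le Ca^2,\qquad\Big|P_z\int(\phi-z)\,d\nu\Big|\le Ca^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and let $r_j=t_1+j\delta$. Put $\phi^\delta=\phi$ up to time $t_1$. For $x\in\X_t$ with $r_j<t\le r_{j+1}$, let $m(x)=\int\phi^\delta d\nu_{x;r_j}$ and let $\phi^\delta(x)$ be the point of $M_t$ nearest to $m(x)$.

Assume that $\phi^\delta$ is $L$-Lipschitz at time $r_j$, with $L\le2$. Then $m$ is $L$-Lipschitz. If $\hat z$ is a point of $M_{r_j}$ nearest to $m(x)$, then $m(x)-\hat z$ is normal at $\hat z$, so
\[
|m(x)-\hat z|\le C\int|\phi^\delta-\hat z|^2d\nu_{x;r_j}\le C\int|\phi^\delta-m(x)|^2d\nu_{x;r_j}\le C\delta .
\]
Thus $m(x)$ lies in the $C\delta$-neighbourhood of $M_t$. There the nearest point projection is well defined and $(1+C\delta)$-Lipschitz \cite[Theorem 4.8]{federer}. By induction $\Lip\phi^\delta\le e^{C(h+\delta)}\le2$ up to time $t_2$.

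The vector $\mathsf n=\phi^\delta-m$ is normal at $\phi^\delta$ and of size $O(\delta)$. For $t_1\le s<t$ we have
\[
\phi^\delta(x)-\int\phi^\delta d\nu_{x;s}=\sum_{s<r_j<t}\int\mathsf n\,d\nu_{x;r_j}+O(\delta).
\]
For $s<t_1$ one has to add $\int_s^{t\wedge t_1}\!\int(\Box\iota)\circ\phi\,d\nu_{x;r}\,dr$, and $\Box\iota$ is bounded and normal. This proves the first estimate for $\phi^\delta$, with $a+\delta$ in place of $a$. The second then follows from (G). A vector $v$ which is normal at $z'$ satisfies $|P_zv|\le C|z-z'||v|$, so the same formula bounds the third expression by $C(a+\delta)^{3/2}+C\delta$.

Let $\phi$ be the pointwise limit of $\phi^\delta$ along an ultrafilter as $\delta\to0$. By the Lipschitz bound the convergence is uniform on compact subsets of each slice, so the estimates pass to the limit.
\end{proof}

With $z=\phi(x)$ and $\xi=P_z(\phi-z)$, we measure the loss of quadratic variation in one step by the symmetric matrix
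\[
K_a(x)=2aP_z-\int\xi\otimes\xi\,d\nu_{x;t-a}.
\]
We write $|K_a|$ for its trace norm. Then $|K_a|\le Ca$, and $|K_a(x)|\le Ca^{3/2}$ if $t\le t_1$. For a smooth family $B$ of symmetric $2$-tensor fields on $M$, the pairing $\ip{B,K_a(x)}$ is taken at $\phi(x)$. By \eqref{eq:taylor} and \eqref{eq:mart},
\begin{equation}\label{eq:dynkin}
\int f\circ\phi\,d\nu_{x;t-a}=f(z)-a\,\Box f(z)-\tfrac12\ip{\Hess f,K_a(x)}+O(a^{3/2}).
\end{equation}

\begin{lemma}\label{lem:beta}
For $x\in\X_t$, $t\le t_2$, there are measurable functions $\beta_x$ and $\beta_x^B$ on $[0,t]$ with the following property. For a Brownian chain from $x$ and partitions of an interval $J\subset[0,t]$ with mesh tending to $0$,
\[
\sum_j\E|K_{a_j}(X_j)|\to\int_J\beta_x,\qquad\sum_j\E\ip{B,K_{a_j}(X_j)}\to\int_J\beta_x^B .
\]
They vanish on $[0,t_1]$, satisfy $0\le\beta_x\le C$ and $|\beta^B_x|\le\|B\|_\infty\beta_x$, and
\begin{equation}\label{eq:step}
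\int|K_a|\,d\nu_{x;s}\le\int_{s-a}^s\beta_x+Ca^{3/2},\qquad\int\ip{B,K_a}\,d\nu_{x;s}=\int_{s-a}^s\beta^B_x+O_B(a^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}
Divide a step of length $a$ starting at $y$ into steps of lengths $a_j$, and let $Z_j$ be the image under $\phi$ of the corresponding chain from $y$. By \eqref{eq:mart},
\[
\E\,(Z_j-Z_0)\otimes(Z_{j+1}-Z_j)=O(\sqrt a\,a_j),\qquad\E|P_{Z_j}-P_{Z_0}|\le C\sqrt a .
\]
Replacing an increment of duration $a_j$ by its tangential part changes its matrix of second moments by $O(a_j^{3/2})$. Therefore
\[
K_a(y)=\sum_j\E K_{a_j}(X_j)+O(a^{3/2}).
\]
It follows that refining a partition of $J$ of mesh $a$ lowers the first sum in the statement by at most $C|J|\sqrt a$, and changes the second by $O_B(|J|\sqrt a)$. Adding a single point changes either sum by $O(a)$. Hence both sums converge as the mesh tends to $0$. The limits are additive in $J$ and of size $O(|J|)$, so they have bounded densities. The remaining assertions follow, \eqref{eq:step} by refining the trivial partition of $[s-a,s]$.
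\end{proof}

The quantity which we will show to vanish is
\[
\eps(s)=\sup\Big\{\int_0^t\beta_x\ :\ t\le s,\ x\in\X_t\Big\}\le Ch .
\]
By the Markov property and \eqref{eq:step}, we also have $\int_0^s\beta_x\le\eps(s)$ when $x$ lies at a time later than $s$.

Let $X$ be a Brownian chain with constant step $a$, and let $S_j\ge0$ be adapted. Then
\begin{equation}\label{eq:weighted}
\E\sum_{j_0\le j<j_1}S_j|K_a(X_j)|\le\big(\eps(s_{j_0})+C\sqrt a\big)\,\E\max_{j_0\le j<j_1}S_j .
\end{equation}
To see this, replace $S$ by its running maximum, sum by parts, and use that $\E[\sum_{j\ge i}|K_a(X_j)|\mid\G_i]\le\eps(s_i)+C\sqrt a$ by \eqref{eq:step}.

\subsection{Proof of Proposition~\ref{prop:morphism}}

The coupling condition enters through the next proposition, which is proved in Section~\ref{sec:key}.

\begin{proposition}\label{prop:key}
If $h$ is small enough, then for $t_1<t\le t_2$, $x,x'\in\X_t$ and $0<\sigma<t-t_0$,
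\begin{align}
|\phi(x)-\phi(x')|&\le\big(1+C\eps(t)+Cd_t(x,x')\big)\,d_t(x,x'),\label{eq:keya}\\
\int_0^t\beta^g_x&\le Ch\,\eps(t)+C\sigma^{-2}\eps(t_0+\sigma).\label{eq:keyb}
\end{align}
\end{proposition}

The initial condition enters through the following lemma.

\begin{lemma}\label{lem:initial}
If $t_1=0$, then $\int_0^t\beta_x^g\le C\sqrt t\,\eps(t)+Ct^3$ for $x\in\X_t$, $0<t\le t_2$.
\end{lemma}

\begin{proof}
Let $\phi(x)=(p,t)$. Choose a smooth function $\varrho$ which equals $d_{g_0}^2(p,\cdot)$ near $p$, with all derivatives bounded uniformly in $p$. Condition (I) for $f=\varrho/4t$ reads
\[
\int\Psi\,d\nu_{x;0}\le2nt,\qquad\Psi=2t\Delta\varrho-\tfrac14|\nabla\varrho|^2+4t^2R .
\]
Let $v$ solve $\Box v=0$ with $v_0=\Psi$. Near $p$ we have $|\nabla\varrho|^2=4\varrho$. At $p$ we have $\Hess\varrho=2g$ and $\Delta^2\varrho=-\frac43R$. Evaluating the right side at $(p,0)$, we find
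\begin{align*}
v(p,t)&=\Psi+t\Delta\Psi+\tfrac{t^2}2\big(\Delta^2\Psi+2\ip{\Ric,\Hess\Psi}\big)+O(t^3)\\
&=(4nt+4t^2R)-\big(2nt+\tfrac83t^2R\big)-\tfrac43t^2R+O(t^3)=2nt+O(t^3).
\end{align*}
Moreover $\Hess v=-2g+O(|z-\phi(x)|+t)$ at $z\in M\times[0,t]$.

Sum \eqref{eq:dynkin} for $v$ along a chain from $x$ with constant step $a$, and let $a\to0$. By \eqref{eq:mart} and Doob's inequality, $\E\max_j|\phi(X_j)-\phi(x)|\le C\sqrt t$. So \eqref{eq:weighted} gives
\[
\int\Psi\,d\nu_{x;0}=v(p,t)+\int_0^t\beta_x^g+O\big(\sqrt t\,\eps(t)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morphism} using Proposition~\ref{prop:key}]
Let $s\le t\le t_2$ and $y\in\X_s$, and let $v\in T_{\phi(y)}M_s$ be a unit vector. By \eqref{eq:centre} and \eqref{eq:tail}, some ball of radius $a^{1/4}$ carries all but $O(a^2)$ of the mass of $\nu_{y;s-a}$. On this ball $\ip{v,\phi}$ has Lipschitz constant at most $1+C\eps(t)+Ca^{1/4}$, by \eqref{eq:keya} or Lemma~\ref{lem:sep}. Extend it from the ball with the same Lipschitz constant and the same bound. Condition (G) bounds the variance of a function $f$ by $2a(\Lip f)^2$. Hence
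\[
K_a(y)\ge-Ca\big(\eps(t)+a^{1/4}\big)P_{\phi(y)} .
\]
It follows that $\beta_x\le\beta_x^g+C\eps(t)$ a.e., for every $x$ at a time up to $t$. Integrating over $[t_1,t]$ and taking $h$ small, we obtain
\begin{equation}\label{eq:epsg}
\eps(t)\le2\sup\Big\{\int_0^{s}\beta_x^g\ :\ s\le t,\ x\in\X_{s}\Big\}.
\end{equation}

If $t_1=0$, then \eqref{eq:epsg} and Lemma~\ref{lem:initial} give $\eps(\sigma)\le C\sigma^3$ for small $\sigma$. If $t_1>0$, then $t_0<t_1$, and $\eps(t_0+\sigma)=0$ for small $\sigma$. In both cases the last term of \eqref{eq:keyb} tends to $0$ with $\sigma$. By \eqref{eq:epsg} we get $\eps(t_2)\le Ch\,\eps(t_2)$, so $\eps(t_2)=0$ if $h$ is small.

Now sum \eqref{eq:dynkin} for a smooth solution $f$ of the heat equation on $M\times[s,t]$ and let $a\to0$. This gives $\int f\circ\phi\,d\nu_{x;s}=f(\phi(x))$. So $\phi$ is a morphism over $[0,t_2]$. Since $h$ does not depend on $t_1$, we reach $T$ from $t_1=0$ in finitely many steps.
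\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

Let $c$ be a smooth function on $[t_0,t]$ which vanishes at both ends. For $\eta>0$ and $a=(t-t_0)/m$ put
\[
s_j=t-ja,\qquad\theta_j=\eta\,c(s_j),\qquad s_j'=s_j-\theta_j,\qquad\kappa_j=(\theta_{j+1}-\theta_j)/a .
\]
We take $\eta$ so small that all $|\theta_j|$ and $|\kappa_j|$ lie below a small constant. Then $\bs'$ is a partition of $[t_0,t]$ with steps $b_j=(1+\kappa_j)a$. The constants $C$ below do not depend on $c$, $\eta$ or $a$.

Let $X,X'$ be the chains from $x,x'$ given by (C), and let $\E_j$ be the conditional expectation given $\G_j$. Put
\[
Z_j=\phi(X_j),\quad Z_j'=\phi(X_j'),\quad w_j=|Z_j'-Z_j|,\quad K_j=K_a(X_j),\quad K_j'=K_{b_j}(X_j').
\]
For $z=(p,s)$ and $z'=(p',s')$, let $F(z,z')$ be a fixed smooth function of $(p,p',s)$ with $0\le F\le d_{g_s}^2(p,p')$, and with $F=d_{g_s}^2(p,p')$ when $p$ and $p'$ are close. We will follow the process
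\[
\Theta_j=F(Z_j,Z_j')+\theta_j^2R(Z_j).
\]
At time $t_0$ the map $\phi$ is $1$-Lipschitz. Hence, with $\bar\kappa=\max_j|\kappa_j|$, condition (C) gives
\begin{equation}\label{eq:upper}
\E\,\Theta_m\le d_t^2(x,x')+\frac n2\sum_ja\kappa_j^2+C\bar\kappa^3 .
\end{equation}

For the lower bound we consider one step and drop the index $j$. Write $Z=(p,s)$ and $Z'=(p',s-\theta)$. Let $\xi,\xi'$ be the tangential parts of the next increments of $Z,Z'$, and let $\lambda=|\xi|+|\xi'|$. Choose measurably a minimizing $g_s$-geodesic $[0,1]\to M$ from $p$ to $p'$. Let $V$ be its initial velocity and $\Pi$ the parallel transport along it from $p'$ to $p$. Note that $|V|+|\theta|\le Cw$ and $\E_j\lambda^2\le Ca$. Put
\[
\zeta=\Pi\xi'-\xi,\qquad A=\frac\kappa2\,g-\theta\Ric,\qquad e=\E_j|\zeta-A\xi|^2,\qquad\omega=w+|\kappa| .
\]
We regard $A$ as a tensor field on all of $M\times[0,T]$, with the numbers $\kappa$ and $\theta$ frozen.

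\begin{lemma}\label{lem:onestep}
We have
\begin{multline*}
\E_j\Theta_{j+1}-\Theta_j\ge\frac e2+\frac n2a\kappa^2+\frac{\kappa^2}4\tr K+\ip{A,K}-\ip{A,K'}\\
-C\big(|\kappa\theta|+w^2\big)|K|-Ca\omega^3-Ca^{3/2}.
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{eq:taylor} in both variables and \eqref{eq:mart}, the expected increment of $F$ is
\[
\tfrac12\E_j\Hess F(\xi\oplus\xi',\xi\oplus\xi')-a\,\partial_sF+O(a^{3/2}),
\]
where the Hessian refers to $g_s\oplus g_{s-\theta}$. We have $\partial_sF=-2\Ric(V,V)+O(w^3)$. The second variation formula gives
\[
\tfrac12\Hess F(\xi\oplus\xi',\xi\oplus\xi')=|\zeta|^2-\Rm(V,\xi,\xi,V)+\theta\ip{V,\dot\Gamma(\xi,\xi)}+O\big(w^2|\zeta|\lambda+w^3\lambda^2\big).
\]
Here $\dot\Gamma$, the time derivative of the Levi-Civita connection, accounts for the use of $g_{s-\theta}$ in the second factor. When $p$ and $p'$ are not close, $w$ is bounded below and both expansions hold trivially.

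We have $\E_j\,\xi\otimes\xi=2aP_Z-K$. So, up to $O(w^2|K|)$, the curvature term cancels against $-a\,\partial_sF$. The term with $\dot\Gamma$ is also $O(w^2|K|)$, because $\tr\dot\Gamma=0$ by \eqref{eq:RF} and the contracted Bianchi identity. Since $|\zeta|\le|\zeta-A\xi|+C\omega\lambda$, the expected increment of $F$ is at least
\begin{equation}\label{eq:F}
\E_j|\zeta|^2-\tfrac14e-Cw^2|K|-Ca\omega^3-Ca^{3/2}.
\end{equation}

Next,
\[
\E_j|\zeta|^2=e+2\E_jA(\xi,\zeta)-\E_j|A\xi|^2,\qquad\E_j|A\xi|^2=2a|A|^2-\ip{A^2,K}.
\]
The cross term can be computed from the two marginal laws, because $A$ is symmetric. Let $\dot A=\nabla_VA-\theta\,\partial_tA$. Since $\|A\|_{C^2}\le C(|\kappa|+|\theta|)\le C\omega$, expansion around $Z$ gives
\begin{align*}
A_{Z'}(\xi',\xi')&=(A+\dot A)(\xi,\xi)+2A(\xi,\zeta)+O\big((|\kappa|+|\theta|)|\zeta-A\xi|^2+\omega^3\lambda^2\big),\\
(1+\kappa)\tr A_{Z'}&=\tr(A+\dot A)+\kappa\tr A-2\theta\ip{\Ric,A}+O(\omega^3)\\
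&=\tr(A+\dot A)+2|A|^2+O(\omega^3).
\end{align*}
Take expectations in the first formula and use $\E_j\,\xi'\otimes\xi'=2a(1+\kappa)P_{Z'}-K'$. With the second formula this yields
\[
2\E_jA(\xi,\zeta)=4a|A|^2+\ip{A+\dot A,K}-\ip{A,K'}+O\big((|\kappa|+|\theta|)e+a\omega^3\big).
\]
Both $\dot A$ and $A^2-\frac{\kappa^2}4g$ are $O(|\kappa\theta|+w^2)$, the former because $\nabla g=0$. As $|\kappa|+|\theta|$ is small, we conclude that
\begin{equation}\label{eq:zeta}
\E_j|\zeta|^2\ge\tfrac34e+2a|A|^2+\tfrac{\kappa^2}4\tr K+\ip{A,K}-\ip{A,K'}-C(|\kappa\theta|+w^2)|K|-Ca\omega^3 .
\end{equation}

Finally, by \eqref{eq:dynkin} and $\Box R=2|\Ric|^2$, the expected increment of $\theta_j^2R(Z_j)$ is
\[
2a\kappa\theta R-2a\theta^2|\Ric|^2+O(\theta^2|K|+a^{3/2})=\frac n2a\kappa^2-2a|A|^2+O(w^2|K|+a^{3/2}).
\]
Together with \eqref{eq:F} and \eqref{eq:zeta} this proves the lemma.
\end{proof}

The sum $\EE=\sum_j\E e_j$ controls how far the two images move apart.

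\begin{lemma}\label{lem:moments}
For $j\le m$,
\[
\E\max_{i\le j}w_i^2\le C\Big(w_0^2+\EE+\sum_{i<j}a\kappa_i^2+a\Big),\qquad\E w_j^3\le C\big(w_0^3+\EE+\bar\kappa^3+\sqrt a\big).
\]
\end{lemma}

\begin{proof}
Let $Y$ be the increment of $Z'-Z$ in step $j$. In $\R^N$ we have $|\xi'-\xi|\le|\zeta-A\xi|+C\omega\lambda$. By \eqref{eq:taylor} for $\iota$, the vector $Y-(\xi'-\xi)$ is bounded by $C(|\xi'-\xi|\lambda+w\lambda^2+a\omega)$ plus the two Taylor remainders. With \eqref{eq:mart} this gives
\[
|\E_jY|\le C\big(\sqrt{ae}+a\omega+a^{3/2}\big),\quad\E_j|Y|^2\le C\big(e+a\omega^2+a^2\big),\quad\E_j|Y|^3\le Ca^{3/2}.
\]
Apply Doob's inequality to the martingale part of $Z'-Z$ and the Cauchy--Schwarz inequality to its drift. We get
\[
\E\max_{i\le j}w_i^2\le Cw_0^2+C\sum_{i<j}\E(e_i+a\omega_i^2+a^2).
\]
Since $w$ is bounded, we also have
\[
\E_jw_{j+1}^3-w_j^3\le3w^2|\E_jY|+Cw\,\E_j|Y|^2+C\E_j|Y|^3\le C\big(e+a\omega^3+a^{3/2}\big).
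\]
Both assertions now follow from Gronwall's lemma.
\end{proof}

Sum Lemma~\ref{lem:onestep} over $j$ and compare with \eqref{eq:upper}. The terms $\frac n2a\kappa_j^2$ cancel. The cubic terms are estimated by Lemma~\ref{lem:moments}, and the resulting multiple $Ch\,\EE$ of $\EE$ is absorbed for small $h$. We are left with
\begin{equation}\label{eq:master}
F(Z_0,Z_0')+\tfrac14\EE+\Sigma\le d_t^2(x,x')+C\sum_j\E\big(|\kappa_j\theta_j|+w_j^2\big)|K_j|+C\big(w_0^3+\bar\kappa^3+\sqrt a\big),
\end{equation}
where
\[
\Sigma=\sum_j\E\Big(\frac{\kappa_j^2}4\tr K_j+\ip{A_j,K_j}-\ip{A_j,K_j'}\Big).
\]

\begin{proof}[Proof of \eqref{eq:keya}]
Take $c=0$, so that $\Sigma=0$. By \eqref{eq:weighted} and Lemma~\ref{lem:moments}, the sum on the right of \eqref{eq:master} is at most $C(\eps(t)+\sqrt a)(w_0^2+\EE+a)$. Since $\eps(t)\le Ch$, we can absorb $\EE$ again. Letting $a\to0$ gives
\[
F(Z_0,Z_0')\le d_t^2(x,x')+C\eps(t)w_0^2+Cw_0^3 .
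\]
Recall that $w_0\le2d_t(x,x')$. If $d_t(x,x')$ is below a fixed small constant, then $F(Z_0,Z_0')\ge w_0^2$, and \eqref{eq:keya} follows. Otherwise it follows from $w_0\le2d_t(x,x')$ alone.
\end{proof}

\begin{proof}[Proof of \eqref{eq:keyb}]
Take $x'=x$ and $c(s)=(t-s)\chi((s-t_0)/\sigma)$, where $\chi:[0,\infty)\to[0,1]$ is smooth, $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$. Then $|c|\le2h$. On $[t_0+\sigma,t]$ we have $c'=-1$. On $[t_0,t_0+\sigma]$ we have $|c'|\le C\sigma^{-1}$ and $|c''|\le C\sigma^{-2}$. Put
\[
\Xi=h\,\eps(t)+\sigma^{-2}\eps(t_0+\sigma).
\]
Split the sum on the right of \eqref{eq:master} according to whether $s_j>t_0+\sigma$ or not. By \eqref{eq:weighted} and Lemma~\ref{lem:moments}, as $a\to0$ the two parts are at most
\[
C\eps(t)(\EE+h\eta^2)+o(1)\qquad\text{and}\qquad C\eps(t_0+\sigma)(\EE+\sigma^{-1}\eta^2)+o(1).
\]
After absorbing $\EE$ we have
\begin{equation}\label{eq:Sigma}
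\limsup_{a\to0}\Sigma\le C\eta^2\,\Xi+O_\sigma(\eta^3).
\end{equation}

The sum $\Sigma$ involves only the laws of $X_j$ and $X_j'$. These are $\nu_{x;s_j}$ and $\nu_{x;s_j'}$, with the same point $x$. Let $\varsigma$ be the inverse of $s\mapsto s-\eta c(s)$, so that $\varsigma(s)=s+\eta c(s)+O_\sigma(\eta^2)$. By \eqref{eq:step},
\begin{align*}
\lim_{a\to0}\Sigma&=\int_{t_0}^t\Big(\frac{\eta^2}4c'^2\beta^g_x+\frac\eta2(c'\circ\varsigma-c')\beta^g_x+\eta(c\circ\varsigma-c)\beta_x^{\Ric}\Big)\\
&=\eta^2\int_{t_0}^t\Big(\big(\tfrac14c'^2+\tfrac12cc''\big)\beta^g_x+cc'\beta^{\Ric}_x\Big)+O_\sigma(\eta^3)\\
&\ge\frac{\eta^2}4\int_0^t\beta^g_x-C\eta^2\,\Xi+O_\sigma(\eta^3).
\end{align*}
Combine this with \eqref{eq:Sigma}, divide by $\eta^2$ and let $\eta\to0$.
\end{proof}

\section{From the morphism to a covering}\label{sec:cover}

Let $\phi$ be the morphism of Proposition~\ref{prop:morphism}, now viewed as a map to $M$. It remains to understand its fibres. We first show that Brownian motion on $M$ uses up all the randomness that (C) permits. This will allow us to lift curves from $M$ to $\X$.

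\subsection{Preliminaries on the fibres}

\begin{lemma}\label{lem:hilbert}
Let $f$ be a bounded $1$-Lipschitz map from $\X_s$ to a Hilbert space, and let $x\in\X_t$. Then the variance of $f$ under $\nu_{x;s}$ is at most $2n(t-s)$.
\end{lemma}

\begin{proof}
Let $u(y)=\int f\,d\nu_{y;s}$, and let $v(r)$ be the variance of $u$ under $\nu_{x;r}$. Along a Brownian chain from $x$, $u$ is a martingale, and the mean square of its increment from $r$ to $r'<r$ is $v(r')-v(r)$. By concentration this is at most $H_n(r-r')$, so $v$ is Lipschitz.

Fix $0<\alpha<\alpha'$ with $\alpha+\alpha'=1$. Divide $[s,t]$ into blocks of length $\ell$. Split each block in the ratio $\alpha:\alpha'$ to get $\bs$, and in the ratio $\alpha':\alpha$ to get $\bs'$. Apply (C) with $x'=x$. Orthogonality of martingale increments and the triangle inequality in $L^2$ give
\begin{align*}
\sum_j\Big(\sqrt{v(s_{j+1})-v(s_j)}-\sqrt{v(s_{j+1}')-v(s_j')}\Big)^2&\le\E|f(X_m)-f(X_m')|^2\\
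&\le n(t-s)(\alpha'-\alpha)\log\frac{\alpha'}{\alpha}.
\end{align*}
As $\ell\to0$, the averages of $|v'|$ over a given part of each block converge to $|v'|$ in $L^1$. So the left side tends to $2(\sqrt{\alpha'}-\sqrt\alpha)^2v(s)$. Now let $\alpha\to1/2$.
\end{proof}

Let $y,y'\in\X_r$ and $s<r$, and put $\lambda=d_r(y,y')/\sqrt{r-s}$. By the gradient property $\nu_{y;s}$ and $\nu_{y';s}$ have the same null sets. Let $k=d\nu_{y;s}/d\nu_{y';s}$. The same property says that no test distinguishes these measures better than the best test between $N(\lambda,2)$ and $N(0,2)$. Hence
\[
\int(k-b)_+\,d\nu_{y';s}=\sup_U\big(\nu_{y;s}(U)-b\,\nu_{y';s}(U)\big)
\]
is at most its value for this Gaussian pair, for all $b\ge0$. The same then holds for every convex function of $k$. With integrals taken against $\nu_{y';s}$, we get
\begin{equation}\label{eq:div}
\int(\sqrt k-1)^2\le\frac{\lambda^2}8,\qquad\int|k-1|^3\le C\lambda^3e^{C\lambda^2},\qquad\int k^4\le e^{3\lambda^2}.
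\end{equation}

In the next two lemmas we index Brownian chains by time, and $I$ denotes mutual information.

\begin{lemma}\label{lem:info}
For a Brownian chain from a point of $\X_t$ and $s<r<t$,
\[
I(X_r;X_s)\le\frac n2\log\frac{t-s}{r-s}.
\]
\end{lemma}

\begin{proof}
By the chain rule along fine partitions of $[r,t]$, it is enough to show that
\[
\int\Ent(\nu_{y;s}\mid\nu_{x;s})\,d\nu_{x;r}(y)\le\frac{na}{2(r-s)}+O(a^{3/2})
\]
as $a\to0$, uniformly for $x\in\X_{r+a}$ and $r-s$ bounded below.

Let $k_y=d\nu_{y;s}/d\nu_{x;s}$. Write $\E$ for integration in $y$ against $\nu_{x;r}$ and $\int$ for integration against $\nu_{x;s}$. Then $\E k_y=1$. Let $\mu=\E\sqrt{k_y}\in[0,1]$. By \eqref{eq:div}, the map $y\mapsto\sqrt{k_y}\in L^2(\nu_{x;s})$ is $(8(r-s))^{-1/2}$-Lipschitz. So Lemma~\ref{lem:hilbert} gives
\[
\int(1-\mu^2)\le\frac{na}{4(r-s)}.
\]
The divergence $\int|k_y-1|^3$ is convex in the reference measure, and $\nu_{x;s}=\E\nu_{y;s}$. So \eqref{eq:div}, \eqref{eq:centre} and \eqref{eq:tail} give $\E\int|k_y-1|^3=O(a^{3/2})$. Furthermore
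\[
\E(\sqrt{k_y}-1)^2=2(1-\mu)=(1-\mu^2)+(1-\mu)^2,
\]
and $(1-\mu)^2\le(1-\mu)^{3/2}\le\E|k_y-1|^3$. The claim now follows from the elementary inequality $k\log k\le k-1+2(\sqrt k-1)^2+C|k-1|^3$.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $y\in\X_t$ and $s=t-\tau\in[0,t)$. For every Borel function $f:\X_s\to[-1,1]$ there is a Borel function $\bar f:M\to[-1,1]$ such that
\[
\int|f-\bar f\circ\phi|\,d\nu_{y';s}\le C_\Lambda\tau^{3/4}\qquad\text{whenever }d_t(y,y')\le\Lambda\sqrt\tau .
\]
\end{lemma}

\begin{proof}
Consider a chain from $y$ and a time $r\in(s,t)$. The short-time expansion of the heat kernel \cite[Chapter 24]{chow} gives
\[
\Ent(\bar\nu_{p,r;s}\mid\vol_{g_s})=-\frac n2\log\big(4\pi e(r-s)\big)+O(r-s)
\]
uniformly in $p$, and likewise with $t$ in place of $r$. Since $\phi$ is a morphism, it follows that $I(X_r;\phi(X_s))=\frac n2\log\frac{t-s}{r-s}+O(\tau)$. By Lemma~\ref{lem:info},
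\[
I\big(X_r;X_s\mid\phi(X_s)\big)=I(X_r;X_s)-I(X_r;\phi(X_s))\le C\tau .
\]
Let $X_s^*$ be obtained by resampling $X_s$ from its conditional law given $\phi(X_s)$. The left side above is the relative entropy of the law of $(X_r,X_s)$ with respect to that of $(X_r,X_s^*)$.

Fix $\delta>0$ and let $U=\{(y_1,y_2)\in\X_r\times\X_s:W_1(\nu_{y_1;s},\delta_{y_2})\le\delta\}$. By \eqref{eq:centre}, $\P[(X_r,X_s)\in U]\to1$ as $r\downarrow s$. Relative entropy decreases when we pass to the partition $\{U,U^c\}$, so
\[
\liminf_{r\downarrow s}\P[(X_r,X_s^*)\in U]\ge e^{-C\tau}.
\]
Hence $\P[d_s(X_s,X_s^*)\le2\delta]\ge e^{-C\tau}$ for every $\delta$, and therefore $\P[X_s\ne X_s^*]\le C\tau$.

Let $\bar f\circ\phi$ be the conditional expectation of $f$ given $\phi$ under $\nu_{y;s}$. Then $\int|f-\bar f\circ\phi|\,d\nu_{y;s}\le\E|f(X_s)-f(X_s^*)|\le C\tau$. We conclude by H\"older's inequality and the last bound in \eqref{eq:div}.
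\end{proof}

From now on, distances in $M$ and $\tilde M$ are measured by the distance $\rho$ of $g_0$, unless another metric is named.

\begin{lemma}\label{lem:local}
There is a constant $C_0$, and for each $\Lambda$ a number $\tau_\Lambda>0$, such that the following hold for $y,y'\in\X_t$ and $0<\tau\le\min(t,\tau_\Lambda)$.
\begin{enumerate}
\item[(i)] If $q\in M$ and $\rho(\phi(y),q)\le2\sqrt\tau$, then there is $y_1\in\X_{t-\tau}$ with $\rho(\phi(y_1),q)\le\sqrt\tau$ and $W_1(\delta_{y_1},\nu_{y;t-\tau})\le C_0\sqrt\tau$.
\item[(ii)] If $\rho(\phi(y),\phi(y'))\le3\sqrt\tau$ and $d_t(y,y')\le\Lambda\sqrt\tau$, then $W_1(\nu_{y;t-\tau},\nu_{y';t-\tau})\le C_0\sqrt\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\nu=\nu_{y;t-\tau}$ and $\nu'=\nu_{y';t-\tau}$. The lower bound for the heat kernel of $M$ near the diagonal provides $c_0>0$, independent of $\Lambda$, with two properties. In (i), the ball of radius $\sqrt\tau$ around $q$ has $\phi_*\nu$-measure at least $c_0$. In (ii), the measure $\phi_*\nu\wedge\phi_*\nu'$ has mass at least $2c_0$.

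Now (i) follows from \eqref{eq:centre}. In (ii), Lemma~\ref{lem:graph} shows that $\nu\wedge\nu'$ has mass at least $c_0$ if $\tau_\Lambda$ is small. Integrate $W_1(\nu,\nu')\le W_1(\nu,\delta_{y_1})+W_1(\delta_{y_1},\nu')$ against this measure and use \eqref{eq:centre}. This gives $c_0W_1(\nu,\nu')\le2\sqrt{H_n\tau}$.
\end{proof}

\subsection{Construction of $\psi$}

Let $\tilde\nu$ denote the transition probabilities on $\tilde M$.

\begin{proposition}\label{prop:psi}
There are $1$-Lipschitz maps $\psi_s:(\tilde M,\varpi^*g_s)\to\X_s$, $0\le s<T$, with dense image, such that $\phi\circ\psi_s=\varpi$ and $\nu_{\psi_r(p);s}=(\psi_s)_*\tilde\nu_{p,r;s}$ for $s<r<T$.
\end{proposition}

\begin{proof}
Put $C_1=5C_0$ and $\Lambda=10C_1$. Let $\tau_i=4^{-i}T$, $\DD_i=\tau_i\mathbb Z\cap[0,T]$ and $\DD=\bigcup_i\DD_i$. We only use indices with $\tau_i\le\tau_\Lambda$.

\emph{Step 1: lifting curves.} Let $s<t$ in $\DD$, let $y\in\X_t$, and let $\gamma:[s,t]\to M$ be Lipschitz with $\gamma(t)=\phi(y)$. Call $i$ \emph{admissible} if $s,t\in\DD_i$ and $\Lip\gamma\le\tau_i^{-1/2}$. An \emph{$i$-track} over $\gamma$ is a family $y_r\in\X_r$, $r\in\DD_i\cap[s,t]$, with
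\[
\rho(\phi(y_r),\gamma(r))\le\sqrt{\tau_i},\qquad W_1(\delta_{y_{r-\tau_i}},\nu_{y_r;r-\tau_i})\le2C_0\sqrt{\tau_i}.
\]
Lemma~\ref{lem:local}(ii) and induction give:
\begin{itemize}
\item[$(*)$] If two $i$-tracks lie over curves which are $\sqrt{\tau_i}$-close, and are within distance $\Lambda\sqrt{\tau_i}$ at some time, then they are within distance $C_1\sqrt{\tau_i}$ at all earlier times.
\end{itemize}
For admissible $i$, Lemma~\ref{lem:local}(i) produces an $i$-track $y^i$ with $y^i_t=y$ and with $C_0$ in place of $2C_0$. By $W_1$-contraction, the restriction of $y^{i+1}$ to $\DD_i$ is an $i$-track. So, by $(*)$, the points $y^i_r$ converge to a point $\hat\gamma(r)$ above $\gamma(r)$, and
\begin{equation}\label{eq:lift}
d_r(\hat\gamma(r),y^i_r)\le2C_1\sqrt{\tau_i},\qquad r\in\DD_i\cap[s,t].
\end{equation}
Again by $(*)$, the lift $\hat\gamma$ does not depend on the choices, and restarting it from $\hat\gamma(r)$ does not change it.

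\emph{Step 2: homotopy invariance.} Let $\gamma,\gamma'$ be $L$-Lipschitz curves with the same end points which are $\sqrt{\tau_i}$-close, where $i$ is admissible and $4L\sqrt{\tau_i}\le1$. We claim that for each $k\ge i$ their lifts from $y$ are within distance $5C_1\sqrt{\tau_k}$ at the times $s+\tau_k$ and $s$. For $k=i$ this follows from $(*)$ and \eqref{eq:lift}. If it holds for $k$, restart both lifts at time $s+\tau_k$. They start within distance $\Lambda\sqrt{\tau_{k+1}}$, and on $[s,s+\tau_k]$ the curves are within distance $2L\tau_k\le\sqrt{\tau_{k+1}}$. So the claim holds for $k+1$. It follows that the two lifts agree at time $s$. Hence the end point of the lift depends only on the homotopy class of the curve.

Fix $x_*\in\X_T$ and $p_*\in\tilde M$ above $\phi(x_*)$. For $s\in\DD\setminus\{T\}$ and $p\in\tilde M$, take a Lipschitz curve in $\tilde M$ from $p_*$ at time $T$ to $p$ at time $s$. Project it to $M$, lift it from $x_*$, and let $\psi_s(p)$ be the end point. Then $\phi\circ\psi_s=\varpi$. If $r\in\DD_i\cap(0,T)$ and $\rho(p,p')\le\sqrt{\tau_i}$, then \eqref{eq:lift} for a geodesic gives
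\[
W_1\big(\nu_{\psi_r(p);r-\tau_i},\delta_{\psi_{r-\tau_i}(p')}\big)\le C\sqrt{\tau_i}.
\]
Using this for large $i$ along a geodesic, we see that $\psi_s$ is $C$-Lipschitz. Any interval with end points in $\DD$ is a union of grid intervals with boundedly many of each length. Hence also
\begin{equation}\label{eq:holder}
W_1\big(\nu_{\psi_r(p);s},\delta_{\psi_s(p)}\big)\le C\sqrt{r-s},\qquad s<r<T\text{ in }\DD .
\end{equation}
For arbitrary $s\in[0,T)$, the measures $\nu_{\psi_r(p);s}$ are therefore $W_1$-Cauchy as $r\downarrow s$ in $\DD$. By \eqref{eq:centre} their limit is a Dirac mass, whose location we call $\psi_s(p)$. Then $\phi\circ\psi_s=\varpi$, the Lipschitz bound and \eqref{eq:holder} hold for all $s$.

\emph{Step 3: transition probabilities.} Let $f$ be a bounded $1$-Lipschitz function on $\X_s$, and let $u(y)=\int f\,d\nu_{y;s}$. Let $\tau=\tau_i$ be small, $\vartheta=\tau^{9/10}$, and $r\in\DD_i$ with $s+\tau+\vartheta\le r<T$. Let $U$ be the ball of radius $\sqrt\vartheta$ around $y_0=\psi_{r-\tau}(p)$. The measures
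\[
\nu_{\psi_r(p);r-\tau}\qquad\text{and}\qquad(\psi_{r-\tau})_*\tilde\nu_{p,r;r-\tau}
\]
have the same image under $\phi$. Both give mass $O(\tau^2)$ to the complement of $U$, the first by \eqref{eq:holder} and \eqref{eq:tail}, the second because $\psi_{r-\tau}$ is Lipschitz.

Truncate $u-u(y_0)$ on $\X_{r-\tau-\vartheta}$ at the levels $\pm\vartheta^{2/5}$. For $y\in U$ this changes its integral against $\nu_{y;r-\tau-\vartheta}$ by $O(\tau^2)$, by (G). Apply Lemma~\ref{lem:graph} at $y_0$ to the truncated function. Since $\phi$ is a morphism, we find that on $U$ the function $u$ differs from a bounded function of $\phi$ by $O(\vartheta^{2/5+3/4})=O(\tau^{207/200})$. Therefore
\[
u(\psi_r(p))=\int u\circ\psi_{r-\tau}\,d\tilde\nu_{p,r;r-\tau}+o(\tau),
\]
uniformly in $p$ and $r$. Iterating and letting $i\to\infty$, we get
\[
u(\psi_r(p))=\int u\circ\psi_{r'}\,d\tilde\nu_{p,r;r'},\qquad s<r'<r<T,\quad r,r'\in\DD .
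\]
Let $r'\downarrow s$, and then approximate an arbitrary $r$ from above, using \eqref{eq:holder} both times. This proves $\nu_{\psi_r(p);s}=(\psi_s)_*\tilde\nu_{p,r;s}$.

For $s>0$ this measure has full support, so $\psi_s$ has dense image; and $\psi_0=\varpi$. Finally, $v=u\circ\psi$ is a smooth solution of the heat equation on $\tilde M\times(s,T)$. By (G) its variance under $\tilde\nu_{p,r;r-\tau}$ is at most $2\tau$. Letting $\tau\to0$ gives $|\nabla v|\le1$. Letting $r\downarrow s$, we see that $f\circ\psi_s$ is $1$-Lipschitz for $\varpi^*g_s$. Since $f$ was arbitrary, so is $\psi_s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The maps $\phi_t$ and $\psi_t$ are provided by Propositions~\ref{prop:morphism} and~\ref{prop:psi} and Lemma~\ref{lem:sep}. Let $\Gamma_r$ be the group of deck transformations $\alpha$ with $\psi_r\circ\alpha=\psi_r$.

Suppose that $\psi_r(\alpha p)=\psi_r(p)$ for one point $p$. We claim that $\alpha\in\Gamma_s$ for all $s<r$. Let $Y$ be Brownian motion on $\tilde M$ from $(p,r)$. On a countable dense set of times containing $s$, the processes $\psi(Y)$ and $\psi(\alpha Y)$ have the same law. The map $\phi$ sends both to $\varpi(Y)$, which determines $Y$. So $(Y_s,\psi_s(Y_s))$ and $(Y_s,\psi_s(\alpha Y_s))$ have the same law. Thus $\psi_s(\alpha Y_s)=\psi_s(Y_s)$ almost surely, and the claim follows by continuity.

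In particular the groups $\Gamma_r$ decrease in $r$. Let $t_\alpha=\sup\{r<T:\alpha\in\Gamma_r\}$, and call $r\in(0,T)$ \emph{regular} if it is none of these countably many numbers. If $r$ is regular, then $\Gamma_r=\bigcap_{s<r}\Gamma_s$, and by the claim $\psi_r$ induces an injection $\tilde M/\Gamma_r\to\X_r$.

Let $\tilde d_s$ be the distance of $\varpi^*g_s$. Fix a regular time $r$ and $p,p'\in\tilde M$. For regular $s<r$ we can write $\tilde d_s(\Gamma_sp,\cdot)=f_s\circ\psi_s$ with a Borel function $f_s$ on $\X_s$. The deck group acts properly discontinuously. So as $s\uparrow r$, the means of $f_s$ under $\nu_{\psi_r(p);s}$ and $\nu_{\psi_r(p');s}$ tend to $0$ and to $\tilde d_r(\Gamma_rp,p')$. Lemma~\ref{lem:sep} and (G) on $\tilde M$ give
\[
d_r(\psi_r(p),\psi_r(p'))\ge\tilde d_r(\Gamma_rp,p').
\]
Hence $\psi_r$ induces an isometric embedding of the complete manifold $\tilde M/\Gamma_r$. Its image is dense and closed, so it is an isometry onto $\X_r$. This proves (ii).

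Suppose that $\X$ is continuous and that $t_\alpha<T$ for some $\alpha$. Choose $r>t_\alpha$ close to $t_\alpha$, and put $x=\psi_r(p)$ and $x'=\psi_r(\alpha p)$. Then $W_1(\nu_{x;s},\nu_{x';s})$ vanishes for $s=0$ and for $s<t_\alpha$, hence also for $s=t_\alpha$. For regular $s\in(t_\alpha,r)$ we have $\alpha\notin\Gamma_s$. So this distance is at least $i_0-C\sqrt{r-s}$, where $i_0>0$ is a lower bound for the injectivity radii of the metrics $g_t$. This contradicts continuity.

Under either hypothesis of (i), therefore, each $\psi_t$ descends to a $1$-Lipschitz map $M\to\X_t$ which is a right inverse of $\phi_t$. Its image is compact and dense. So it is the inverse of $\phi_t$, and both maps are isometries. \qed

\section{Proof of Theorem~\ref{thm:compact}(ii)}\label{sec:compact}

We apply Bamler's compactness theorem \cite[Theorem 7.4]{bamler2}, with $0$ as a distinguished time, and pass to the future completion \cite[Section 4]{bamler2}. Along a subsequence we obtain an $\mathbb F$-limit $\X$, which is an $H_n$-concentrated metric flow of full support over $[0,T)$. There is a set of times $J\ni0$ of full measure with the following property. For $t\in J$, the spaces $\supp\nu_{x_i;t}$ and $\X_t$ lie isometrically in a common metric space, and each $y\in\X_t$ is a limit of points $y_i\in\supp\nu_{x_i;t}$. Whenever $y_i\to y$, we have $\nu_{y_i;s}\to\nu_{y;s}$ in $W_1$ for $s\le t$ in $J$. It remains to verify (G), (C) and (I).

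\emph{Times in $J$.} Condition (G) and the contraction $W_2(\nu_{x;s},\nu_{x';s})\le d_t(x,x')$ pass to the limit. For a partition $\bs=(s_0>\dots>s_m)$ define a map $N_{\bs}$ from $\X_{s_0}$ to the $m$-fold iterated $L^2$-Wasserstein space over $\X_{s_m}$ by
\[
N_{(s_m)}=\mathrm{id},\qquad N_{\bs}(x)=(N_{(s_1,\dots,s_m)})_*\nu_{x;s_1}.
\]
These maps are $1$-Lipschitz by $W_2$-contraction. Choosing optimal couplings measurably, step by step from the last to the first, we see that the least possible value of the left side of (C) is $W_2^2(N_{\bs}(x),N_{\bs'}(x'))$.

By induction on $m$, $y_i\to y$ implies $N^i_{\bs}(y_i)\to N_{\bs}(y)$. Indeed, weak convergence follows from the induction hypothesis and the continuous mapping theorem, and \eqref{eq:tail} improves it to convergence in $W_2$. So (C) holds in $\X$ for partitions contained in $J$.

\emph{Arbitrary end points.} Let $s<s_*<t_*<t$ with $s_*,t_*\in J$. For a bounded Lipschitz function $f$ on $\X_s$ and $u(y)=\int f\,d\nu_{y;s}$, we have
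\[
\int e^u\,d\nu_{x;s_*}\le e^{(t-s)(\Lip f)^2}\int e^u\,d\nu_{x;t_*}.
\]
By concentration, $u$ along a Brownian chain is continuous in time in mean square. Letting $s_*\to s$ and $t_*\to t$ gives (G).

Next take couplings from time $t_*$ to time $s_*$. Add independent moves on $[t_*,t]$ and on $[s,s_*]$, and merge them with the adjacent steps. By concentration this increases the bound on the mean square distance by at most $H_n(t-t_*+s_*-s)$. In the limit we obtain (C) for all partitions whose inner points lie in $J$. In particular $W_2$-contraction holds at all times.

\emph{Arbitrary inner points.} Let $\bs'$ arise from $\bs$ by lowering one inner point $s_j$ to $s_j'$. Let the two chains follow the same trajectory up to step $j$, so that $X_j'$ has law $\nu_{X_j;s_j'}$ given $X_j$, and couple them optimally afterwards. Concentration and $W_2$-contraction give
\[
W_2^2(N_{\bs}(x),N_{\bs'}(x))\le H_n(s_j-s_j').
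\]
Thus $N_{\bs}(x)$ is continuous in the inner points, and (C) holds in general.

\emph{The initial condition.} If $g_0^i\to g_0$ in $C^2$, then along a further subsequence $\X_0$ is identified with a closed subset of $(M,d_{g_0})$, in such a way that the measures $\nu_{y_i;0}$ converge weakly on $M$. Enlarging $\X_0$ to $M$ does not affect the axioms. Inequality (I) passes to the limit for $t\in J$. For any other $t$, integrate it against $\nu_{x;t_*}$ and let $t_*\uparrow t$ in $J$. \qed

\end{document}
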